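\documentclass[a4paper,oneside,reqno]{amsart}

\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\meta}{\mathrm{meta}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\isom}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\chr}{char}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
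\newtheorem{Itheorem}{Theorem}
\renewcommand{\theItheorem}{\Alph{Itheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Inotation}[Itheorem]{Notation}

\title[Metabelian birational Grothendieck conjecture]{The metabelian birational Grothendieck conjecture in higher dimensions, away from characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely generated field of Kronecker dimension at least two and of characteristic different from two is determined, up to purely inseparable extension, by the maximal metabelian quotient of its absolute Galois group.
Moreover, every isomorphism between two such quotients agrees on abelianizations with an isomorphism of fields.
This strengthens a theorem of Pop, and the derived length two is the least possible.
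\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The anabelian conjectures of A.~Grothendieck \cite{Gr} have a birational part, whose weak form reads as follows:

\begin{quote}\itshape
Let $K_1$ and $K_2$ be infinite fields, each finitely generated over its prime field, with absolute Galois groups $G_{K_i}$ and perfect closures $K_i^{\perf}$. Then
\[
K_1^{\perf}\cong K_2^{\perf}\iff G_{K_1}\cong G_{K_2}.
\]
\end{quote}

The \emph{dimension} of a finitely generated field will always mean its Kronecker dimension: the transcendence degree over $\FF_p$ in characteristic $p$, and one plus the transcendence degree over $\QQ$ in characteristic zero.
In dimension one, that is, for global fields, the statement above is due to J.~Neukirch \cite{Ne} and K.~Uchida \cite{U76,U77}.
In dimension at least two, it is a theorem of F.~Pop \cite{P94,P00}; see also \cite{Sz}.

\bigskip
\noindent{\bf Solvable quotients of the absolute Galois group}
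\bigskip

For a profinite group $G$, we denote by $G'$ and $G''$ the first two terms of the closed derived series, and we put $G^{\ab}=G/G'$ and $G^{\meta}=G/G''$.
More generally, $G^{m}$ denotes the largest quotient of derived length at most $m$.
This paper concerns the following question:

\begin{quote}\itshape
What is the least $m$ for which the profinite group $G_K^m$ determines the finitely generated field $K$?
\end{quote}

M.~Sa\"idi and A.~Tamagawa \cite{ST} proved that $m=3$ suffices for number fields.
They have also announced a version for finitely generated fields in which $m$ grows with the dimension.
In characteristic $p$ and dimension at least two, F.~Bogomolov and Yu.~Tschinkel \cite{BT} and F.~Pop \cite{P12} recovered the perfect closure of $K\overline{\FF}_p$ from the Galois group of its maximal pro-$\ell$ abelian-by-central extension.
That extension is a tower of three abelian extensions of $K$, since the roots of unity must be adjoined first.
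In the other direction, $m=1$ does not suffice even to determine the dimension (Remark~\ref{rem:abelian}).

Our first result shows that, in dimension at least two and characteristic different from two, the answer is $m=2$.
We know of no earlier proof of this in any such dimension.

\begin{Itheorem}[Corollary~\ref{cor:meta}]\label{thm:A}
Let $K_1$ and $K_2$ be finitely generated fields of dimension at least $2$, with $\chr K_1\neq 2$. Then
\[
K_1^{\perf}\cong K_2^{\perf}\iff G_{K_1}^{\meta}\cong G_{K_2}^{\meta}.
\]
Moreover, for every isomorphism $\Phi\colon G_{K_1}^{\meta}\to G_{K_2}^{\meta}$, the isomorphism $\Phi^{\ab}\colon G_{K_1}^{\ab}\to G_{K_2}^{\ab}$ is induced by a field isomorphism $K_1^{\perf}\to K_2^{\perf}$.
The latter is unique in characteristic zero, and unique up to a power of Frobenius in positive characteristic.
\end{Itheorem}

The theorem is absolute: $\Phi$ is not assumed to respect a base field, a cyclotomic character, or any inertia group.
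To recover the field alone, a quotient of the commutator subgroup of fixed finite exponent is enough.

\begin{Itheorem}[Corollary~\ref{cor:small}]\label{thm:B}
Let $K_1$ and $K_2$ be as in Theorem~\ref{thm:A}.
Let $\widetilde K_i$ be the maximal abelian extension of exponent dividing $210$ of the maximal abelian extension of $K_i$. Then
\[
K_1^{\perf}\cong K_2^{\perf}\iff \Gal(\widetilde K_1/K_1)\cong\Gal(\widetilde K_2/K_2).
\]
\end{Itheorem}

We do not treat global fields, and our argument does not reach characteristic two.
The reason for the second restriction is that $G_K^{\meta}$ gives us access to a cup product only when one of the two factors is a character of $G_K$.
We therefore start from quadratic characters, which are also Kummer classes; see Remark~\ref{rem:two}.

The proof has four steps.
First, a theorem of P.~G\l adki and M.~Marshall \cite{GM}, which rests on the theory of rigid elements \cite{AEJ}, matches the Abhyankar valuations of $K_1$ and $K_2$ through square classes.
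Second, we show that the full decomposition groups in $G_K^{\ab}$ of valuations of maximal rank are then matched too.
This is the only step that needs more than quadratic data.
Third, Uchida's class-field-theoretic argument \cite{U77} gives isomorphisms between corresponding curves over finite fields lying on models of $K_1$ and $K_2$.
Finally, we bound the degrees of the functions transported by these isomorphisms, and pass to a limit in which the curves become generic.

Sections~\ref{sec:val}, \ref{sec:dec}, \ref{sec:curves} and~\ref{sec:limit} carry out these four steps in order.
Theorems~\ref{thm:A} and~\ref{thm:B} are deduced in Section~\ref{sec:main}.

\section*{Notation and conventions}

Subgroups of profinite groups are closed, generation is topological, and homomorphisms are continuous.
For a field $K$, we put $A_K=G_K^{\ab}$.
For a prime $\ell\ne\chr K$, we write $\chi_\ell\colon A_K\to\FF_\ell^\times$ for the cyclotomic character.

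Valuations are taken up to equivalence.
A valuation $v$ of $K$ has valuation ring $O_v$, maximal ideal $\mm_v$, residue field $\kappa(v)$, henselization $K_v$, and inertia and decomposition groups $I_v\subset D_v\subset A_K$.
If $\chr K\neq2$, we write
\[
K^\times/2=K^\times/K^{\times2}=H^1(K,\ZZ/2),
\]
and we let $T_v\subset U_v\subset K^\times/2$ be the images of $1+\mm_v$ and of $O_v^\times$.
If $\chr\kappa(v)\neq2$, then $T_v$ is the kernel of $K^\times/2\to K_v^\times/2$.

Let $K$ be finitely generated of dimension $d\geq1$.
A valuation $v$ is \emph{Abhyankar} if the rational rank of its value group and the dimension of $\kappa(v)$ add up to $d$.
The value group and the residue field are then finitely generated.
A \emph{prime divisor} is an Abhyankar valuation with value group $\ZZ$.
A \emph{flag} is a valuation $w$ whose value group is $\ZZ^d$, ordered lexicographically.
A flag and all its coarsenings are Abhyankar, and $\kappa(w)$ is finite.
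We call $w$ \emph{odd} if $\chr\kappa(w)\neq2$.
The coarsening of $w$ of rank $d-1$ is denoted by $w^\flat$.
The field $\kappa(w^\flat)$ is a global field, and the flags refining $w^\flat$ correspond to its finite places.

We use three standard facts.

\begin{enumerate}[leftmargin=3.2em]
\item[(Ap)]
Finitely many pairwise independent valuations satisfy weak approximation.
If $v_1,\dots,v_s$ are merely pairwise incomparable, then $\bigcap O_{v_i}\to\prod\kappa(v_i)$ is surjective \cite[Theorems~2.4.1 and~3.2.7]{EP}.
The second statement applies to the extensions of one valuation to a finite extension field.

\item[(Ch)]
Let $M/K$ be a finite Galois extension of infinite finitely generated fields, let $\sigma\in\Gal(M/K)$, and let $n$ be an integer invertible in $K$.
Then some flag of $K$ of residue characteristic prime to $n$ is unramified in $M$ and has $\langle\sigma\rangle$ as a decomposition group.
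Indeed, Chebotarev's theorem \cite{Se} gives a suitable closed point of a regular model, and a regular system of parameters there defines the flag.
Consequently, every open subgroup of $A_K$ is generated by the groups $D_w$ contained in it, where $w$ runs over the flags of residue characteristic prime to $n$.

\item[(GW)]
Let $u_1,\dots,u_s$ be distinct discrete valuations of rank one of a field $F$, and let $n$ be a prime power.
If $n$ is even, assume that $\chr F\ne2$ and that $F(\mu_n)/F$ is cyclic.
Then $H^1(F,\ZZ/n)\to\prod H^1(F_{u_i},\ZZ/n)$ is surjective.
This is the Grunwald--Wang theorem for valued fields; see \cite[\S5]{Sa} and \cite{LR}.
\end{enumerate}

The following notation is in force throughout the paper.

\begin{Inotation}\label{not:basic}
Let $\Sigma$ be a set of primes containing $2,3,5,7$.
For a field $K$, let $\Pi_K$ be the quotient of $G_K$ by the intersection of the kernels of all homomorphisms $G_K'\to\ZZ/\ell$ with $\ell\in\Sigma$.
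It is a characteristic quotient of $G_K^{\meta}$, and $\Pi_K^{\ab}=A_K$.
Let $K_1$ and $K_2$ be finitely generated fields of dimension at least $2$, with $\chr K_1\ne2$.
We fix an isomorphism
\[
\Phi\colon\Pi_{K_1}\isom\Pi_{K_2},
\]
and we denote by
\[
\alpha\colon A_{K_1}\isom A_{K_2},\qquad
\beta\colon H^1(K_1,\ZZ/2)\isom H^1(K_2,\ZZ/2)
\]
the isomorphisms $\Phi^{\ab}$ and $a\mapsto a\circ\alpha^{-1}$.
\end{Inotation}

\section{Group-theoretical reconstruction of cup products and valuations}\label{sec:val}

In this section, we determine which cup products can be read from $\Pi_K$, and we use the quadratic ones to match valuations.

\begin{lemma}\label{lem:cup}
Let $L/K$ be a finite abelian extension of fields, let $H\subset\Pi_K$ be the image of $G_L$, and let $\ell\in\Sigma$.
\begin{enumerate}[(1)]
\item We have $H^1(L,\ZZ/\ell)=\Hom(H,\ZZ/\ell)$ as $\Gal(L/K)$-modules.
\item Let $a\in H^1(K,\ZZ/\ell)$ and $y\in H^1(L,\ZZ/\ell)$.
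Then $a\cup y=0$ in $H^2(L,\ZZ/\ell)$ if and only if there is a homomorphism $H\to\mathrm{GL}_3(\FF_\ell)$ of the form
\[
\begin{pmatrix}1&a&*\\0&1&y\\0&0&1\end{pmatrix}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) holds because $G_K'\subset G_L$.
For (2), the cup product vanishes exactly when such a homomorphism exists on $G_L$: the upper right entry is, up to sign, a cochain whose coboundary is $a\cup y$.
Since $a$ vanishes on $G_K'$, the image of $G_K'$ is an abelian group killed by $\ell$.
So the homomorphism factors through $H$.
\end{proof}

\begin{lemma}\label{lem:witt}
We have $\chr K_2\ne2$ and $\beta(-1)=-1$.
For $x,z\in K_1^\times/2$, we have $x\cup z=0$ if and only if $\beta(x)\cup\beta(z)=0$.
\end{lemma}

\begin{proof}
The last assertion is Lemma~\ref{lem:cup} for $L=K$ and $\ell=2$.

On an infinite finitely generated field of characteristic different from $2$, the cup product of square classes is non-degenerate.
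Indeed, by (Ch), a non-square $z$ is represented by a unit with non-square residue at some odd flag.
Then $z\cup x\neq0$ for any $x$ whose value is not divisible by $2$.
Since $H^2(F,\ZZ/2)=0$ for fields $F$ of characteristic $2$, it follows that $\chr K_2\ne2$.

Now use additive notation.
The identity $x\cup(x+(-1))=0$ holds in both fields.
It gives $\beta(x)\cup(\beta(-1)+(-1))=0$ for all $x$, and so $\beta(-1)=-1$.
\end{proof}

The quadratic form $\langle1,x\rangle$ represents $z$ if and only if $z\cup(-x)=0$.
Thus $\beta$ preserves $-1$ and the value sets of binary forms.
In the terminology of \cite{GM}, it is an isomorphism of quadratic hyperfields, and the following theorem applies to it.

\begin{theorem}[{G\l adki--Marshall \cite[Theorem~7.5]{GM}}]\label{thm:GM}
The fields $K_1$ and $K_2$ have the same dimension $d$.
Consider the Abhyankar valuations whose residue field is not finite of characteristic $2$.
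The condition
\[
\beta(T_{v_1})=T_{v_2}
\]
defines a bijection $v_1\leftrightarrow v_2$ between these valuations of $K_1$ and of $K_2$.
It preserves the rational rank of the value group and the relation of coarsening.
If the residue fields are infinite, then also $\beta(U_{v_1})=U_{v_2}$.
\end{theorem}

\begin{corollary}\label{cor:flags}
The bijection of Theorem~\ref{thm:GM} has the following properties.
\begin{enumerate}[(1)]
\item Prime divisors correspond to prime divisors.
If $u_1\leftrightarrow u_2$, then $u_1(x)\equiv u_2(\beta(x))\pmod 2$ for all $x\in K_1^\times$.
\item Odd flags correspond to odd flags.
If $w_1\leftrightarrow w_2$, then $w_1^\flat\leftrightarrow w_2^\flat$.
\end{enumerate}
\end{corollary}

\begin{proof}
Prime divisors are the Abhyankar valuations $u$ of rational rank one, and $U_u$ consists of the classes of even order.
Flags are the Abhyankar valuations having a coarsening of each rational rank $1,\dots,d$.
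\end{proof}

\section{Group-theoretical reconstruction of decomposition groups}\label{sec:dec}

For an odd flag $w$, Theorem~\ref{thm:GM} identifies only the image of $D_w$ in $A_K/2$.
In this section, we recover all of $D_w$ (Proposition~\ref{prop:dec}).
The principle is that knowledge of $D_w$ at a prime $\ell$ determines the part of $D_w$ prime to $\ell$.

\begin{notation}\label{not:local}
Let $K$ be $K_1$ or $K_2$, let $w$ be an odd flag of $K$, and put $v=w^\flat$.
Let $\ell\ne\chr\kappa(w)$ be a prime.
Cohomology has coefficients in $\ZZ/\ell$.
Let $L/K$ be a finite abelian extension of degree prime to $\ell$, with $\mu_\ell\subset L$.
\end{notation}

Let $M/K$ be finite and separable, and let $w'$ extend $w$.
The field $M_{w'}$ is also henselian for the coarsening of rank $d-1$.
The residue field $\lambda$ of that coarsening is the henselization of a global field at a finite place.

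\begin{definition}
A class in $H^1(M_{w'})$ is \emph{residual} if it is inflated from $H^1(\lambda)$.
In particular, every class unramified for $w'$ is residual.
\end{definition}

Suppose that $\mu_\ell\subset M$.
The residue exact sequences show that $H^*(M_{w'})$ is a free $H^*(\lambda)$-module.
A basis is given by the products of distinct members of $t_1,\dots,t_{d-1}$, the Kummer classes of a system of uniformizers for the coarsening.
Moreover, $H^1(\lambda)$ has dimension two, and its cup product is a perfect pairing.
We conclude:
\begin{equation}\label{eq:line}
\parbox{0.8\textwidth}{the annihilator in $H^1(M_{w'})$ of a non-zero residual class is a line, and this line consists of residual classes.}
\end{equation}

\begin{lemma}\label{lem:approx}
Suppose that $\mu_\ell\subset M$.
Every residual class in $H^1(M_{w'})$ is the localization of a class in $H^1(M)$ that vanishes at all other extensions of $w$.
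\end{lemma}

\begin{proof}
An extension of $w$ to $M$ is an extension $v'$ of $v$ together with a place of $\kappa(v')$ above the place defined by $w$.
By weak approximation in each $\kappa(v')$, we can choose non-zero elements of these fields with the required Kummer classes at those places.
By (Ap), they lift to one element of $M$ that is a unit at every $v'$.
We take its Kummer class.
\end{proof}

The next lemma is a local--global principle for annihilators.

\begin{lemma}\label{lem:ann}
With Notation~\ref{not:local}, let $a_0\in H^1(K_w)$ be a non-zero residual class.
For $y\in H^1(L)$, the following are equivalent:
\begin{enumerate}[(a)]
\item there is $a\in H^1(K)$ with localization $a_0$ at $w$ such that $a\cup y=0$ in $H^2(L)$;
\item $a_0\cup y=0$ in $H^2(L_{w'})$ for every extension $w'$ of $w$ to $L$.
\end{enumerate}
In particular, taking $y=0$, we see that $a_0$ is the localization of a global class.
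\end{lemma}

\begin{proof}
Clearly (a) implies (b).
Assume (b).
Let $M$ be the compositum of the cyclic extensions of $L$ defined by the conjugates of $y$ under $\Gal(L/K)$.
It is Galois over $K$.
Fix an extension $w''$ of $w$ to $M$, and let $w'$ be its restriction to $L$.

The class $a_0$ remains non-zero over $L_{w'}$, because $[L_{w'}:K_w]$ is prime to $\ell$.
By (b) and \eqref{eq:line}, the localizations at $w'$ of all conjugates of $y$ lie on one line.
This line is spanned by a residual class $b$ with $a_0\cup b=0$.
So $M_{w''}$ is either $L_{w'}$ or the cyclic extension defined by $b$.
In both cases, the restriction of $a_0$ to $L_{w'}$ is the corestriction of a residual class of $M_{w''}$.
In the second case this is the norm criterion for the vanishing of a cyclic algebra, applied over $\lambda$.
Dividing by $[L_{w'}:K_w]$, we obtain a residual class $c\in H^1(M_{w''})$ with
\[
\cores_{M_{w''}/K_w}(c)=a_0.
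\]

By Lemma~\ref{lem:approx}, there is $x\in H^1(M)$ that localizes to $c$ at $w''$ and to $0$ at the other extensions of $w$.
Put $a=\cores_{M/K}(x)$.
Its localization at $w$ is the sum of the local corestrictions, which is $a_0$.
The restriction of $a$ to $L$ is a sum of corestrictions from $M$ to $L$, and $y$ vanishes over $M$.
The projection formula now gives $a\cup y=0$.
\end{proof}

By (b), the classes $y$ of Lemma~\ref{lem:ann} form a $\Gal(L/K)$-submodule of $H^1(L)$.
We denote the quotient module by $Q(L,a_0)$.

\begin{lemma}\label{lem:scalar}
In the situation of Lemma~\ref{lem:ann}, assume that $\ell=2$ or that $a_0$ is unramified.
Then $Q(L,a_0)\neq0$.
An element $\sigma\in\Gal(L/K)$ acts on $Q(L,a_0)$ as a scalar if and only if it lies in the image of $D_w$.
The scalar is then $\chi_\ell(\sigma)^{-1}$.
\end{lemma}

\begin{proof}
By (b), cup product with $a_0$ gives an equivariant injection
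\[
Q(L,a_0)\hookrightarrow\bigoplus_{w'\mid w}a_0\cup H^1(L_{w'}).
\]
By \eqref{eq:line} and Lemma~\ref{lem:approx}, the image contains an element with exactly one non-zero component.
An element $\sigma$ outside the image of $D_w$ moves this component to another summand, so it is not a scalar.

Let $\sigma$ lie in the image of $D_w$.
It fixes every $w'$, since $L/K$ is abelian.
If $\ell=2$, then $H^1(K_w)\to H^1(L_{w'})$ is an injection of spaces of dimension $d+1$.
So $\sigma$ acts trivially on each summand.
If $a_0$ is unramified, its annihilator is the line of unramified classes.
Each summand is then the group of homomorphisms from the tame inertia group of $L_{w'}$ to $\ZZ/\ell$, on which $\sigma$ acts by $\chi_\ell(\sigma)^{-1}$.
\end{proof}

\begin{proposition}\label{prop:dec}
With Notation~\ref{not:basic}, let $w_1\leftrightarrow w_2$ be odd flags.
\begin{enumerate}[(1)]
\item We have $\alpha(D_{w_1})=D_{w_2}$.
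\item If $\ell\in\Sigma$ is odd and differs from both residue characteristics, then $\chi_\ell\circ\alpha=\chi_\ell$ on $D_{w_1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with a general observation.
Let $\ell\in\Sigma$ differ from both residue characteristics.
Suppose that $\alpha$ matches the images of the $D_{w_i}$ in $A_{K_i}/\ell$.
Suppose also that it matches two classes $a_i\in H^1(K_i,\ZZ/\ell)$ whose localizations $a_{i,0}$ satisfy the hypotheses of Lemma~\ref{lem:scalar}.
Let $L_i/K_i$ be abelian extensions of degree prime to $\ell$ that correspond under $\alpha$, large enough that both contain $\mu_\ell$.

Condition (a) of Lemma~\ref{lem:ann} asks for a character $a$ that agrees with $a_i$ on $D_{w_i}$ and satisfies $a\cup y=0$.
By Lemma~\ref{lem:cup}, this condition is preserved by $\Phi$.
So $\Phi$ induces an equivariant isomorphism $Q(L_1,a_{1,0})\cong Q(L_2,a_{2,0})$.
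By Lemma~\ref{lem:scalar}, $\alpha$ then matches the prime-to-$\ell$ parts of $D_{w_1}$ and $D_{w_2}$, compatibly with $\chi_\ell$.

We apply the observation first with $\ell=2$.
The images of the $D_{w_i}$ modulo $2$ are matched because $\beta(T_{w_1})=T_{w_2}$.
Choose $a_1\in U_{w_1^\flat}\setminus T_{w_1}$.
Then $a_2=\beta(a_1)$ lies in $U_{w_2^\flat}\setminus T_{w_2}$, by Theorem~\ref{thm:GM} and Corollary~\ref{cor:flags}.
Both localizations are therefore non-zero and residual.
Hence $\alpha$ matches the Sylow $\ell$-subgroups of $D_{w_1}$ and $D_{w_2}$ for every odd prime $\ell$.

Next, let $\ell$ be as in (2); at least one of $3,5,7$ qualifies.
The Sylow $\ell$-subgroup of $I_{w_i}$ is finite, being a quotient of $(\ZZ_\ell/(q_i-1))^d$, where $q_i=\#\kappa(w_i)$.
That of $D_{w_i}/I_{w_i}$ is $\ZZ_\ell$, because the extensions of a finite field are cyclotomic.
So a character $D_{w_i}\to\ZZ/\ell$ is unramified exactly when it kills the torsion of the Sylow $\ell$-subgroup.
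By the previous paragraph, $\alpha$ preserves this property.
Lemma~\ref{lem:ann} provides $a_1\in H^1(K_1,\ZZ/\ell)$ with non-zero unramified localization, and the observation applies again.
It matches the Sylow $2$-subgroups, which finishes (1), and it also gives (2).
\end{proof}

\section{Specialization to curves over finite fields}\label{sec:curves}

We call $v$ a \emph{curve valuation} if $v=w^\flat$ for some flag $w$ and $\kappa(v)$ has odd positive characteristic.
In this section, we show that corresponding curve valuations have isomorphic residue fields, compatibly with $\beta$ (Proposition~\ref{prop:curve}).

\begin{lemma}\label{lem:lift}
For a curve valuation $v$ of $K$, the natural surjection $A_{\kappa(v)}\to D_v/I_v$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $n$ be a prime power and $b\in H^1(\kappa(v),\ZZ/n)$.
We must find a character of $G_K$ that is unramified at $v$ with residue $b$.

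If $n$ is odd, put $F=K$.
If $n$ is even, let $F$ be the decomposition field of $v$ in $K(\mu_n)$.
In the latter case $F(\mu_n)/F$ is cyclic, since $\kappa(v)$ has odd positive characteristic.
The same then holds for the residue fields of the coarsenings of the extensions of $v$ to $F$.
In both cases, $v$ splits completely in $F$.

Any family of $\ZZ/n$-valued characters of the residue fields of the extensions of $v$ to $F$ lifts to one character of $G_F$ unramified at all of them.
We see this by induction on the rank.
Group the valuations according to their coarsenings $u$ of rank one, and apply the induction hypothesis on each $\kappa(u)$.
Then inflate to the fields $F_u$ and use (GW).

Prescribe $b$ at one extension of $v$ and $0$ at the others.
The corestriction to $K$ of the resulting character is as required.
\end{proof}

The proof of the next lemma follows Uchida \cite{U77}; see also \cite{CSLMS}.
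We include it because we do not assume that Frobenius elements are preserved.

\begin{lemma}\label{lem:uchida}
Let $\kappa_1$ and $\kappa_2$ be global function fields.
Suppose that an isomorphism $\gamma\colon A_{\kappa_1}\to A_{\kappa_2}$ maps decomposition groups onto decomposition groups according to a bijection between places.
Then there are a field isomorphism $\theta\colon\kappa_1\to\kappa_2$ and $e\in\hat\ZZ^\times$ such that $\gamma$ is the $e$-th power of the isomorphism induced by $\theta$.
\end{lemma}

\begin{proof}
We use the same letter $y$ for corresponding places, and write $\hat\kappa_{i,y}$ for the completion.
By class field theory, $D_y$ is the profinite completion of $\hat\kappa_{i,y}^\times$.
Its torsion subgroup has order $\#\kappa(y)-1$.
The degrees of the places have greatest common divisor one.
Hence the two constant fields have the same cardinality, and the degrees of places are preserved.

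The subgroup of $A_{\kappa_i}$ fixing the constant extension of degree $n$ is generated by the $D_y$ with $n\mid\deg y$.
So $\gamma$ induces an automorphism $e$ of the quotient $\deg\colon A_{\kappa_i}\to\hat\ZZ$.
Replacing $\gamma$ by $\gamma^{1/e}$, we may assume that $\gamma$ commutes with $\deg$.

The group $\hat\kappa_{i,y}^\times$ consists of the elements of $D_y$ whose degree lies in $\ZZ$.
So $\gamma$ gives isomorphisms $\hat\kappa_{1,y}^\times\cong\hat\kappa_{2,y}^\times$ preserving orders.
They also preserve principal units, which form the Sylow subgroup of the units at the characteristic.
Together, these maps define an isomorphism of id\`ele groups that commutes with the reciprocity maps.
Taking kernels, we get an isomorphism $\theta\colon\kappa_1^\times\to\kappa_2^\times$ preserving orders and principal units.
It induces multiplicative bijections $\theta_y$ between the residue fields.
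It remains to prove that $\theta$, extended by $\theta(0)=0$, is additive.

Let $g\in\kappa_1$ be non-constant with only simple zeros, and put $f=1-g$.
The functions $1-\theta(f)$ and $\theta(g)$ have the same polar divisor.
The first vanishes at every zero of the second, because $f$ is a principal unit there.
Their quotient thus has no poles, so it is constant.
At a zero of $f$, both functions take the value $1$.
Therefore
\begin{equation}\label{eq:add}
\theta(g)+\theta(1-g)=1.
\end{equation}

Given $y$ and $c\in\kappa(y)\setminus\{0,1\}$, there is such a $g$ with $g(y)=c$.
Indeed, choose any $g_0$ with $g_0(y)=c$, and a place $y'\ne y$.
The ray class group of conductor $y$, taken modulo the class of $y'$, is finite.
By Chebotarev's theorem, the class of the divisor of $g_0$ contains a place $y''\neq y,y'$.
This gives $g$ with $g(y)=c$ and with divisor $y''-ny'$ for some $n>0$.

Reducing \eqref{eq:add} at $y$, we get $\theta_y(c)+\theta_y(1-c)=1$ for all such $y$ and $c$.
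So, for arbitrary $g\neq0,1$, the two sides of \eqref{eq:add} agree at almost every place, and hence they are equal.
Since also $\theta(-1)=-1$, the map $\theta$ is additive.
By continuity, it induces the isomorphism of id\`ele groups above, and hence $\gamma$.
\end{proof}

\begin{proposition}\label{prop:curve}
With Notation~\ref{not:basic}, let $v_2$ be a curve valuation of $K_2$, and let $v_1\leftrightarrow v_2$.
Then there is a field isomorphism
\[
\theta\colon\kappa(v_1)\isom\kappa(v_2)
\]
with the following property.
If $x\in O_{v_1}^\times$, and if $h\in O_{v_2}^\times$ represents $\beta(x)$, then $\theta(\bar x)/\bar h$ is a square in $\kappa(v_2)$.
\end{proposition}

\begin{proof}
Let $w$ run over the odd flags refining $v_i$.
The groups $D_w$ contain $I_{v_i}$, and they generate $D_{v_i}$ by (Ch).
Let $E_i$ be their intersection.
By Corollary~\ref{cor:flags} and Proposition~\ref{prop:dec}, $\alpha$ matches the two families of groups $D_w$.
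So it maps $D_{v_1}$ onto $D_{v_2}$ and $E_1$ onto $E_2$.

In the abelianized Galois group of a global function field, the decomposition groups of two distinct places intersect trivially.
Lemma~\ref{lem:lift} therefore gives $E_2=I_{v_2}$.
It also shows that the groups $D_w/E_2$ are not finitely generated.
If $\kappa(v_1)$ were a number field, then $D_w/E_1$ would be a quotient of the abelianized Galois group of a $p$-adic field, which is finitely generated.
Hence $v_1$ is a curve valuation too, and $E_1=I_{v_1}$.

By Lemma~\ref{lem:lift}, $\alpha$ now induces an isomorphism $A_{\kappa(v_1)}\cong A_{\kappa(v_2)}$ that matches decomposition groups.
We take $\theta$ from Lemma~\ref{lem:uchida}.
The exponent $e\in\hat\ZZ^\times$ has no effect on quadratic characters, which gives the stated property.
\end{proof}

\section{Passage from curves to the function field}\label{sec:limit}

In this section, we assemble the isomorphisms of Proposition~\ref{prop:curve} into an embedding $K_1\to K_2^{\perf}$ that induces $\beta$ (Proposition~\ref{prop:embed}).
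We need the following elementary case of a rigidity principle for morphisms that agree on closed points; compare \cite{St}.

\begin{lemma}\label{lem:rigid}
Let $g$ and $g'$ be non-constant functions on a smooth connected projective curve over an algebraically closed field with prime field $\FF$.
Suppose that, for all but finitely many monic irreducible $P\in\FF[T]$, every zero of $P(g)$ is a zero of $P(g')$.
If $\FF=\QQ$, then $g'=g$.
If $\FF=\FF_p$, then $g'=g^{p^i}$ for some $i\in\ZZ$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\PP^1\times\PP^1$ be the image of $(g,g')$.
For all but finitely many points $(x,x')\in\Gamma$ with $x\in\overline\FF$, the element $x'$ is conjugate to $x$ over $\FF$.
If $\FF=\QQ$, we take $x\in\QQ$ and find that $\Gamma$ is the diagonal.

Let $\FF=\FF_p$.
The curve $\Gamma$ has infinitely many $\overline\FF$-points, so it is defined over some $\FF_{p^m}$.
For $m\mid n$, it has $p^n+O(p^{n/2})$ points over $\FF_{p^n}$.
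All but a bounded number of them satisfy $x'=x^{p^i}$ or $x=x'^{\,p^i}$ for some $0\le i\le n/2$.
If $\Gamma$ were none of the curves with these equations, B\'ezout's theorem would allow only $O(p^{n/2})$ such points.
This is impossible for large $n$.
\end{proof}

Replacing $K_2$ by a finite purely inseparable extension changes neither its absolute Galois group nor its perfect closure.
After such a replacement, we may write $K_2=K_0(C)$.
Here $K_0$ is finitely generated of dimension $d-1\geq1$, and $C$ is a smooth projective geometrically connected curve over $K_0$.
We denote its genus by $g_C$, and we put $p=\chr K_2$.

\begin{notation}\label{not:ultra}
Extend $C$ to a smooth projective family $\mathcal C\to B$ with geometrically connected fibres, where $B$ is a regular model of $K_0$ of finite type over $\ZZ[1/2]$.
Choose closed points $b_1,b_2,\dots$ of $B$ such that every non-empty open subset contains all but finitely many of them.
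Let $p_j$ be the characteristic of $\kappa(b_j)$.
Thus $p_j=p$ if $p>0$, and $p_j\to\infty$ if $p=0$.

A regular system of parameters at $b_j$ is also one at the generic point of the fibre $\mathcal C_{b_j}$.
It defines a curve valuation $v_{2,j}$ of $K_2$, whose residue field is the function field of that fibre.
Let $v_{1,j}\leftrightarrow v_{2,j}$, and let $\theta_j$ be as in Proposition~\ref{prop:curve}.
Let $F_j\supset\kappa(v_{2,j})$ be the function field of the geometric fibre.

Fix a non-principal ultrafilter on the set of indices.
From now on, ``almost all $j$'' refers to this ultrafilter.
Let $\kk$ be the ultraproduct of the fields $\overline{\kappa(b_j)}$, and let $\Omega$ be the ultraproduct of the fields $F_j^{\perf}$.
The field $\kk$ is algebraically closed, and reduction gives embeddings
\[
K_0\subset\kk,\qquad K_2\subset\kk(C)\subset\Omega.
\]
\end{notation}

The subfield $\kk(C)$ consists exactly of the classes of sequences $g_j\in F_j$ of bounded degree.
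To see this, fix a relatively ample line bundle on $\mathcal C$.
Every function of degree at most $\delta$ on a fibre is a quotient of two sections of a power of this bundle, and the power depends only on $\delta$.
For large powers, the spaces of sections commute with base change.
Since the $p_j$ are odd, it follows that an element of $\kk(C)$ that is a square in $\Omega$ is already a square in $\kk(C)$.

The closed points of $C$ are prime divisors of $K_2$.
The parity of the order of a function at such a point is unchanged by extension of scalars, since $p\neq2$.

\begin{lemma}\label{lem:generic}
Every $x\in K_1^\times$ is a unit at $v_{1,j}$ for almost all $j$.
\end{lemma}

\begin{proof}
The elements that are integral at $v_{1,j}$ for almost all $j$ form a valuation ring $O$ of $K_1$.
Suppose that $O\neq K_1$.
A valuation has at most one coarsening of rank one.
So we can choose a closed point $u_2$ of $C$ such that the corresponding prime divisor $u_1$ is independent of $O$.
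By (Ap), there is $x$ in the maximal ideal of $O$ with $u_1(x)=-1$.

Let $h\in K_2^\times$ represent $\beta(1+x)$.
By Corollary~\ref{cor:flags}, it has odd order at $u_2$.
On the other hand, for almost all $j$ we have $1+x\in T_{v_{1,j}}$, and hence $h\in T_{v_{2,j}}$.
Thus $h$ is a square in $\Omega$, and so in $\kk(C)$.
This is a contradiction.
\end{proof}

We therefore have a field embedding
\[
\iota_0\colon K_1\to\Omega,\qquad x\mapsto(\theta_j(\bar x))_j.
\]
By Proposition~\ref{prop:curve}, $\iota_0(x)$ and $\beta(x)$ have the same class in $\Omega^\times/2$.
We call $f\in K_1$ \emph{moving} if $\iota_0(f)\notin\kk$.
Moving elements exist: take $f_0$ such that $\beta(f_0)$ has odd order at some closed point of $C$.
They generate $K_1$, since $f+f_0$ is moving whenever $f$ is not.

For a moving $f$ and almost all $j$, we write
\begin{equation}\label{eq:sep}
\theta_j(\bar f)=g_j(f)^{q_j(f)},
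\end{equation}
where $q_j(f)\ge1$ is a power of $p_j$ and $g_j(f)\in F_j$ defines a separable map to $\PP^1$.

\begin{lemma}\label{lem:degree}
Let $f$ and $f'$ be moving.
\begin{enumerate}[(1)]
\item The degree of $g_j(f)$ is bounded by a constant for almost all $j$.
\item The ratio $q_j(f)/q_j(f')$ takes one value for almost all $j$.
This value is $1$ if $p=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a monic $P\in\ZZ[T]$ of degree $5$ that is separable modulo $p_j$ for almost all $j$.
Let $h\in K_2^\times$ represent $\beta(P(f))$.
For almost all $j$, the reduction of $h$ has at most $n$ zeros and poles on the geometric fibre, with $n$ independent of $j$.

Write $g_j=g_j(f)$, and let $\delta$ be its degree.
We have $P(\theta_j(\bar f))=P(g_j)^{q_j(f)}$, and $q_j(f)$ is odd.
So $P(g_j)$ is a square times the reduction of $h$.
Hence all but at most $n$ of the zeros of $P(g_j)$ are multiple.
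The five fibres of $g_j$ over the roots of $P$ thus contain at most $5\delta/2+n$ points in total.
The Riemann--Hurwitz formula gives
\[
2g_C-2\ \geq\ -2\delta+5\delta-\Bigl(\frac{5\delta}2+n\Bigr)=\frac\delta2-n.
\]

(2) Suppose that $r_j=q_j(f)/q_j(f')$ tends to infinity along the ultrafilter.
Then
\[
\theta_j(\overline{f+f'})=\bigl(g_j(f)^{r_j}+g_j(f')\bigr)^{q_j(f')}.
\]
The function in parentheses is separable, and its degree is at least $r_j-\deg g_j(f')$.
By (1) for $f'$, this tends to infinity.
So $f+f'$ is moving and contradicts (1).
By symmetry, both $r_j$ and $r_j^{-1}$ are bounded for almost all $j$.
As $r_j$ is an integral power of $p_j$, the assertion follows.
\end{proof}

We now remove the common inseparable degree by putting
\[
\iota\colon K_1\to\Omega,\qquad x\mapsto\bigl(\theta_j(\bar x)^{1/q_j(f_0)}\bigr)_j.
\]
This is again a field embedding.
Since $q_j(f_0)$ is odd, we still have
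\begin{equation}\label{eq:square}
\iota(x)=\beta(x)\quad\text{in }\Omega^\times/2\qquad(x\in K_1^\times).
\end{equation}

\begin{lemma}\label{lem:algebraic}
We have $\iota(K_1)\subset K_2^{\perf}$.
\end{lemma}

\begin{proof}
It suffices to treat a moving element $f$.
By Lemma~\ref{lem:degree}, the sequence $g_j(f)$ defines a non-constant separable function $g\in\kk(C)$.
Moreover, $\iota(f)=g$ if $p=0$, and $\iota(f)=g^{p^i}$ for some $i\in\ZZ$ if $p>0$.

Let $P$ be a monic irreducible polynomial over the prime field, and let $h_P\in K_2^\times$ represent $\beta(P(f))$.
By \eqref{eq:square},
\begin{equation}\label{eq:div}
\operatorname{div}P(g)\equiv\operatorname{div}h_P\pmod 2
\end{equation}
on $C_{\kk}$.
For all but finitely many $P$, no root of $P$ is a branch value of $g$.
The zeros of $P(g)$ are then simple, so they lie in $C(\overline K_0)$ by \eqref{eq:div}.
The graph of $g$ thus contains infinitely many $\overline K_0$-points.
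Hence $g\in\overline K_0(C)$.

Let $\sigma\in\Aut(\overline K_0/K_0)$.
Since $\sigma$ fixes $h_P$, the divisors of $P(g)$ and $P(g^\sigma)$ are congruent modulo $2$.
For all but finitely many $P$, the zeros of $P(g)$ are simple and are not poles of $g^\sigma$.
They are then zeros of $P(g^\sigma)$.
The functions $g$ and $g^\sigma$ have the same degree, so Lemma~\ref{lem:rigid} gives $g^\sigma=g$.
Therefore $g\in K_0^{\perf}(C)\subset K_2^{\perf}$.
\end{proof}

As $p\neq2$, we may identify the square classes of $K_2^{\perf}$ with those of $K_2$.

\begin{proposition}\label{prop:embed}
With Notation~\ref{not:basic}, there is a field embedding $\iota\colon K_1\to K_2^{\perf}$ that induces $\beta$ on square classes.
\end{proposition}

\begin{proof}
We take $\iota$ as above, and consider the homomorphism
\[
\varepsilon\colon K_1^\times\to K_2^\times/2,\qquad\varepsilon(x)=\iota(x)/\beta(x).
\]
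By \eqref{eq:square}, each $\varepsilon(x)$ becomes a square in $\kk(C)$.
It therefore defines a constant extension of $K_2$.
So $\varepsilon$ takes values in the subgroup $K_0^\times/2$.

Let $u_2$ be a closed point of $C$, and let $u_1\leftrightarrow u_2$.
By Corollary~\ref{cor:flags},
\[
u_2(\iota(x))\equiv u_2(\beta(x))\equiv u_1(x)\pmod 2\qquad(x\in K_1^\times).
\]
By (Ap), the rank one valuations $u_2\circ\iota$ and $u_1$ are equivalent.
So, for $x\in1+\mm_{u_1}$, both $\iota(x)$ and $\beta(x)$ lie in $T_{u_2}$.
In other words,
\begin{equation}\label{eq:eps}
\varepsilon(1+\mm_{u_1})\subset\ker\bigl(K_0^\times/2\to\kappa(u_2)^\times/2\bigr).
\end{equation}
This kernel is finite.
For two distinct prime divisors, (Ap) gives $K_1^\times=(1+\mm_{u_1})(1+\mm_{u_1'})$.
Hence $\varepsilon$ has finite image.

Let $K_0'$ be the extension of $K_0$ generated by the square roots of this image.
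The field $K_0$ is infinite and finitely generated, hence Hilbertian \cite[Theorem~13.4.2]{FJ}.
Choose a separable function $t\in K_0(C)$.
For infinitely many $c\in K_0$, the place $t=c$ of $K_0(t)$ is inert in $K_0'(C)$.
The closed point $u_2$ of $C$ above such a place has residue field linearly disjoint from $K_0'$.
For these points, \eqref{eq:eps} shows that $\varepsilon(1+\mm_{u_1})$ is trivial.
Using two of them, we conclude that $\varepsilon$ is trivial.
\end{proof}

\section{Bi-anabelian results for finitely generated fields}\label{sec:main}

In this section, we show that the embedding just constructed identifies the perfect closures, and we compare it with $\alpha$.
For an isomorphism $\iota\colon K_1^{\perf}\to K_2^{\perf}$, we write $\iota_*\colon A_{K_1}\to A_{K_2}$ for the induced isomorphism.

\begin{theorem}\label{thm:main}
With Notation~\ref{not:basic}, the following hold.
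\begin{enumerate}[(1)]
\item There is a field isomorphism $\iota\colon K_1^{\perf}\to K_2^{\perf}$ inducing $\beta$.
It is unique in characteristic zero, and unique up to a power of Frobenius in positive characteristic.
\item There is $e\in\hat\ZZ^\times$ such that $\alpha(\sigma)=\iota_*(\sigma)^e$ for all $\sigma\in A_{K_1}$.
\item If $\Sigma$ is the set of all primes, then $\alpha=\iota_*$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Extend the embedding $\iota$ of Proposition~\ref{prop:embed} to $K_1^{\perf}$.
The dimensions agree, so $K_2^{\perf}$ is a finite separable extension of the image.

An odd flag $w_2$ of $K_2$ restricts along $\iota$ to an odd flag $w$ of $K_1$, and $\beta(T_w)\subset T_{w_2}$.
Both $T_w$ and $T_{w_2}$ have index $2^{d+1}$, so equality holds.
That is, $w\leftrightarrow w_2$.
By Theorem~\ref{thm:GM}, every odd flag of $K_1$ therefore has only one extension.
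By (Ch), some odd flag splits completely.
Hence $\iota$ is an isomorphism.

For uniqueness, let $\rho$ be an automorphism of $K_2^{\perf}$ that is trivial on square classes.
Write $K_2=K_0(C)$ as in Section~\ref{sec:limit}.
For each closed point $u$ of $C$, the valuations $u\circ\rho$ and $u$ are congruent modulo $2$, hence equivalent.
Let $f\in K_2\setminus K_0$.
Then $P(f)$ and $P(\rho(f))$ have the same zeros for every polynomial $P$ over the prime field.

If $p=0$, Lemma~\ref{lem:rigid} gives $\rho(f)=f$.
If $p>0$, we apply the lemma to $f$ and to a $p$-power of $\rho(f)$ lying in $K_2$.
It gives $\rho(f)=f^{p^{i(f)}}$ for some $i(f)\in\ZZ$.
If $f$ and $f'$ have linearly independent divisors, then $\rho(ff')=\rho(f)\rho(f')$ forces $i(f)=i(f')$.
Any two functions can be compared in this way with a third, so $i(f)$ is constant.
Since $K_2\setminus K_0$ generates $K_2$, uniqueness follows.

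(2) We have seen that $\iota$ induces the bijection between odd flags.
By Proposition~\ref{prop:dec}(1), the automorphism $\gamma=\iota_*^{-1}\circ\alpha$ of $A_{K_1}$ preserves $D_w$ for every odd flag $w$.
By (Ch), it preserves every open subgroup.
An automorphism of a finite abelian group that preserves every subgroup is a power map.
Passing to the limit, we find $e\in\hat\ZZ^\times$ with $\gamma(\sigma)=\sigma^e$ for all $\sigma$.

(3) Let $\ell\ne p$ be an odd prime.
By Proposition~\ref{prop:dec}(2) and (Ch), we have $\chi_\ell\circ\gamma=\chi_\ell$.
Thus $e\equiv1$ modulo $[K_1(\mu_\ell):K_1]$.
Every positive integer divides one of these degrees.
This follows from Dirichlet's theorem if $p=0$, and from Zsigmondy's theorem if $p>0$.
Hence $e=1$.
\end{proof}

\begin{corollary}\label{cor:meta}
Theorem~\ref{thm:A} holds.
It also holds with $G_{K_i}^{\meta}$ replaced by $G_{K_i}^m$, for any $m\geq2$.
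\end{corollary}

\begin{proof}
Let $\Sigma$ be the set of all primes.
An isomorphism $G_{K_1}^m\cong G_{K_2}^m$ induces an isomorphism $\Pi_{K_1}\cong\Pi_{K_2}$, to which we apply Theorem~\ref{thm:main}(1) and~(3).
Conversely, a field and its perfect closure have the same absolute Galois group.
\end{proof}

\begin{corollary}\label{cor:small}
Theorem~\ref{thm:B} holds.
\end{corollary}

\begin{proof}
For $\Sigma=\{2,3,5,7\}$, we have $\Pi_{K_i}=\Gal(\widetilde K_i/K_i)$.
We apply Theorem~\ref{thm:main}(1).
\end{proof}

\begin{remark}\label{rem:abelian}
Corollary~\ref{cor:meta} fails for $m=1$.
Indeed, the fields $K=\FF_q(t_1,\dots,t_d)$ with $d\geq2$ all have isomorphic groups $A_K$.

To see this, we compute the dual group $H^1(K,\QQ/\ZZ)$.
Its $p$-primary part is divisible of countably infinite rank.
For $\ell\ne p$ and any field $k$ of characteristic $p$, Faddeev's split exact sequence \cite[\S6.9]{GS} gives
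\[
H^1(k(t),\QQ_\ell/\ZZ_\ell)\cong H^1(k,\QQ_\ell/\ZZ_\ell)\oplus\bigoplus_{x}H^0\bigl(\kappa(x),\QQ_\ell/\ZZ_\ell(-1)\bigr),
\]
where $x$ runs over the closed points of $\mathbb A^1_k$.
So, for $d\geq2$, the $\ell$-primary part is the direct sum of $\QQ_\ell/\ZZ_\ell$ and of countably infinitely many copies of $\ZZ_\ell/(q^n-1)$ for each $n\geq1$.
This does not depend on $d$.
\end{remark}

\begin{remark}\label{rem:two}
The hypothesis $\chr K_1\neq2$ first enters through Theorem~\ref{thm:GM}, and square classes are used again in Section~\ref{sec:limit}.
In characteristic two, the cup product of quadratic characters is zero, so an odd prime $\ell$ would have to take over this role.
If $\mu_\ell\not\subset K$, however, Lemma~\ref{lem:cup} gives only part of the cup product on $H^1(K(\mu_\ell),\ZZ/\ell)$.
For a field with constant field $\FF_2$, this happens for every odd $\ell$.
We leave characteristic two open.
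\end{remark}

\end{document}
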